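\documentclass{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Vizing's theorem for linear 3-uniform hypergraphs,\\ up to a subpolynomial error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hypergraph is linear if no two edges share more than one vertex, and its chromatic index is the least number of matchings into which its edges can be partitioned. Molloy and Reed showed in 2000 that a linear 3-uniform hypergraph with maximum degree $D$ has chromatic index at most $D+D^{2/3+o(1)}$. Kang, K\"uhn, Methuku and Osthus lowered the exponent to $21/32$ when $D$ is not too small compared with the number of vertices $n$. We prove the bound $D+D^{\eps}+(\log n)^{O(1)}$ for every fixed $\eps>0$. In particular, every Steiner triple system of order $n$ is the union of $n/2+n^{o(1)}$ matchings.

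The main step is to construct, in a $D$-regular linear $k$-uniform hypergraph with $D$ at least polylogarithmic in $n$, a random matching which misses \emph{each} vertex with probability at most $D^{-1/(k-2)+\eps}$. The method also gives new bounds on the chromatic index and the list chromatic index for every $k\geq 3$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Partitioning the edges of a hypergraph into few matchings is a problem as old as Kirkman's schoolgirl problem of 1850. A \emph{$k$-graph} is a hypergraph whose edges all have $k$ vertices. Its \emph{maximum codegree} is the largest number of edges containing a pair of vertices, and it is \emph{linear} if this is at most 1. A \emph{matching} is a set of pairwise disjoint edges, and the \emph{chromatic index} $\chi'(H)$ is the least number of matchings which cover the edges of $H$. For background, see the survey of Kang, Kelly, K\"uhn, Methuku and Osthus~\cite{survey}.

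Vizing's theorem~\cite{vizing} says that a linear 2-graph with maximum degree $D$ has chromatic index at most $D+1$. No comparable bound is known for 3-graphs. The classical examples are Latin squares, where matchings are partial transversals, and \emph{Steiner triple systems}, in which every pair of vertices lies in exactly one edge. A Steiner triple system of order $n$ has degree $(n-1)/2$, and Meszka, Nedela and Rosa~\cite{MNR} made the following conjecture, in a slightly more precise form.

\begin{conjecture}\label{conj:MNR}
Every Steiner triple system of order $n>7$ has chromatic index at most $(n+5)/2$.
\end{conjecture}

A single matching in these examples is now well understood. Following work of Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY}, Montgomery~\cite{montgomery} proved that, for large $n$, every Latin square of order $n$ has a partial transversal with $n-1$ cells, and every Steiner triple system of order $n$ has a matching missing at most 4 vertices. These proofs rely on the hypergraph being dense and pseudorandom. To colour a hypergraph by removing one matching after another, one needs to work with whatever sparse hypergraph remains, and to ensure that no vertex is missed too often.

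The general bounds come from the semi-random method of R\"odl~\cite{rodl}. Pippenger and Spencer~\cite{PS} proved that a linear $k$-graph with maximum degree $D$ has chromatic index $D+o(D)$, and Kahn~\cite{kahn} extended this to list colouring. Molloy and Reed~\cite{MR} reduced the error term in both results to $O(D^{1-1/k}\log^4D)$. For $n$-vertex $k$-graphs with $D\geq \exp((\log n)^{\Omega(1)})$, Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} lowered the exponent for the chromatic index by $\Theta(k^{-3})$. For $k=3$ their error term is $D^{21/32+o(1)}$. We show that the exponent can be made arbitrarily small.

\begin{theorem}\label{thm:vizing}
For each $\eps>0$ there is some $C$ such that every linear $3$-graph $H$ with $n\geq 3$ vertices and maximum degree $D$ satisfies $\chi'(H)\leq D+D^{\eps}+(\log n)^C$.
\end{theorem}

This gives Conjecture~\ref{conj:MNR} up to a subpolynomial error.

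\begin{corollary}
Every Steiner triple system of order $n$ has chromatic index at most $n/2+n^{o(1)}$.
\end{corollary}

Theorem~\ref{thm:vizing} is the case $k=3$, $\Delta=1$ of the following result, after adjusting $\eps$ and $C$.

\begin{theorem}\label{thm:general}
For each $k\geq 3$ and $\eps>0$ there is some $C$ such that every $k$-graph $H$ with $n\geq 3$ vertices, maximum degree $D\geq 1$ and maximum codegree $\Delta$ satisfies
\[
\chi'(H)\leq D+CD(\Delta/D)^{\frac1{k-2}-\eps}+\Delta(\log n)^C.
\]
\end{theorem}

The obstacle to such bounds is already present for one matching. Alon, Kim and Spencer~\cite{AKS} showed that a $D$-regular linear $k$-graph has a matching missing at most a proportion $D^{-1/(k-1)+o(1)}$ of its vertices. This is the density at which a typical vertex of a random set stops lying in edges inside that set, so it is the natural limit of the semi-random method (see also Vu~\cite{vu} and Gould and Kelly~\cite{GK}). For $k\geq 4$, the exponent was improved by $\Theta(k^{-3})$ in~\cite{KKMO}. We reach the exponent $1/(k-2)$, and we do so at every vertex, which is what colouring requires.

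A \emph{fractional matching} assigns non-negative weights to the edges so that the \emph{load} of each vertex, the total weight of the edges containing it, is at most 1. It has \emph{codegrees at most $\alpha$} if the edges containing any two given vertices have total weight at most $\alpha$.

\begin{theorem}\label{thm:random}
For each $k\geq 3$ and $\eps>0$ there is some $C$ for which the following holds. Let $H$ be a $k$-graph on $n\geq 3$ vertices with a fractional matching whose codegrees are at most $\alpha\leq(\log n)^{-C}$. Then there is a random matching in $H$ which covers each vertex of load $1$ with probability at least $1-\alpha^{1/(k-2)-\eps}$.
\end{theorem}

For $k=3$ the exponent is optimal: every matching in a Steiner triple system of order $n\equiv 1 \pmod 6$ misses a vertex, and there $\alpha=2/(n-1)$. Our methods also apply to the \emph{list chromatic index} $\chi'_\ell(H)$, the least $s$ such that the edges can be properly coloured from any lists of $s$ colours each.

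\begin{theorem}\label{thm:list}
For each $k\geq 3$ and $\eps>0$ there is some $C$ such that every linear $k$-graph $H$ with $n\geq 3$ vertices and maximum degree $D$ satisfies $\chi'_\ell(H)\leq D+D^{1-1/(k-1)+\eps}+(\log n)^C$.
\end{theorem}

We begin with a semi-random matching and enlarge it along alternating paths. The idea of augmenting a semi-random matching is not new. It is done with alternating paths in~\cite{KPSY} and with augmenting stars in~\cite{KKMO}, while the addition structure in~\cite{montgomery} moves uncovered vertices through a reserved matching. What is new here is a way to repeat the augmentation for logarithmically many rounds in an arbitrary hypergraph, correcting the accumulated random errors in each round.

In Section~\ref{sec:expo} we fix notation and sketch the proof. The remaining sections are outlined at the start of Section~\ref{sec:prelim}, and Section~\ref{sec:final} discusses what our methods leave open.

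\section{Exposition}\label{sec:expo}

\subsection{Notation}
Let $H$ have vertex set $V$ and edge set $E$. For $y\in\R^E$, define $\partial y\in \R^V$ by $\partial y(v)=\sum_{e\ni v}y(e)$. We write $\one_S$ for the indicator vector of $S$, and $\one=\one_V$. Thus, if $U$ is the set of vertices missed by a matching $M$, then $\one_U=\one-\partial\one_M$. Products, absolute values and inequalities of vectors are taken coordinatewise, and $\omega(S)=\sum_{v\in S}\omega(v)$. We write $a=b\pm c$ if $|a-b|\leq c$. In a hierarchy, $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and all the constants to its right.

\subsection{Proof sketch}
Suppose that $H$ is linear and $D$-regular, and that $M$ is a random-like matching whose uncovered set $U$ resembles a random set with density $p$.

\smallskip\noindent\textbf{Alternating paths.}
Consider a path $e_1,f_1,e_2,\ldots,f_{m-1},e_m$ in which each $f_i$ is in $M$, consecutive edges share one vertex, and the other $t=(k-2)m+2$ vertices of the edges $e_i$ are in $U$. Replacing the edges $f_i$ by the edges $e_i$ covers these $t$ \emph{inputs} and uncovers $t-k$ \emph{outputs}. We expect about $p(Dp^{k-2})^m$ such paths through each vertex of $U$. This is large if $p\geq D^{-1/(k-2)+\eps}$ and $m$ is a large constant. Covering most of $U$ with disjoint paths should then multiply $p$ by about $1-k/t$.

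\smallskip\noindent\textbf{Keeping the inputs independent.}
To count paths, we take the $t$ inputs from $t$ independent random sets. A round therefore consists of \emph{stages} arranged in a $t$-ary tree of bounded height, each taking its inputs from the outputs of its children. The stages at the bottom cover the current set $U$ with random edges and delete the edges of $M$ that these meet. This makes $U$ larger by a constant factor, but gives fresh independent sets. The higher stages then reduce the density by a much larger constant factor.

\smallskip\noindent\textbf{Correcting imbalances.}
The main difficulty is that some errors do not shrink with $U$. Suppose that $H$ contains a $k$-partite piece on about $D$ vertices, loosely joined to the rest of $H$. The differences between the numbers of uncovered vertices in its classes can be changed only by the joining edges. A random fluctuation created while $p$ is large will eventually exceed $pD$, unless these particular edges are used to undo it.

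We deal with all such imbalances at once. We maintain that, after two steps of smoothing by the random walk on $H$, the vector $\one_U$ is very close to $\partial y$ for some $y$ with entries at most $p/D$ in absolute value. A least-squares argument shows that random fluctuations in the choice of edges have such a representation with much smaller entries (Lemma~\ref{lem:ridge}). At the start of each round we use $y$ to choose the probabilities of the random edges, so that the fresh sets have almost uniform density whatever happened before.

\section{Preliminaries}\label{sec:prelim}
In Section~\ref{sec:tech} we state our technical theorem, and in Section~\ref{sec:derive} we deduce the other results from it. We then fix our constants and collect concentration inequalities. Section~\ref{sec:greedy} gives the semi-random process that we use, and Section~\ref{sec:imbalance} the tools for correcting imbalances. We choose an initial matching in Section~\ref{sec:initial}, and augment it in Section~\ref{sec:rounds}.

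\subsection{The technical theorem}\label{sec:tech}

\begin{theorem}\label{thm:tech}
Let $k\geq 3$ and $\alpha\ll c\ll\eps\ll 1/k$. Let $H$ be a $k$-graph with a fractional matching $x$ which has $\partial x=\one$ and codegrees at most $\alpha$. Let $\Omega$ be a family of functions $V\to[0,1]$, and suppose that $|V|,|\Omega|\leq\exp(\alpha^{-c})$. Then $H$ has a matching whose set $U$ of uncovered vertices satisfies
\[
\omega(U)\leq \alpha^{\frac1{k-2}-2\eps}\omega(V)+\alpha^{-\eps}\qquad\text{for each }\omega\in\Omega.
\]
\end{theorem}

\subsection{Derivation of the main results}\label{sec:derive}
In each proof we may assume that $\eps$ is small. A fractional matching with codegrees at most $\alpha$ can be \emph{padded} as follows. Take $N=\lceil\alpha^{-2}\rceil$ disjoint copies of it. For each vertex $v$ of load less than 1, add all $k$-sets of copies of $v$ as edges, with equal weights chosen to bring the loads up to 1. The new codegrees are at most $(k-1)/(N-1)\leq\alpha$, and the new edges contain no copy of a vertex of load 1.

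\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let $\omega\geq 0$ be supported on the vertices of load 1, with maximum value 1. By the minimax theorem, it suffices to find, for each such $\omega$, a matching with $\omega(U)\leq\alpha^{1/(k-2)-\eps}\omega(V)$. Pad the fractional matching, put $\omega$ on every copy, and apply Theorem~\ref{thm:tech} with $\eps/3$, which is possible if $C$ is large. In some copy, the uncovered weight is at most $\alpha^{1/(k-2)-2\eps/3}\omega(V)+\alpha$. As $\omega(V)\geq 1$, this is enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $C_0$ be given by Theorem~\ref{thm:random} and let $d_0=\lceil\Delta(\log n)^{C_0}\rceil$. For $d=D,D-1,\ldots,d_0+1$ in turn, suppose that the remaining hypergraph has maximum degree at most $d$. Apply Theorem~\ref{thm:random} with all weights $1/d$, and remove the resulting random matching. Each vertex of degree $d$ is missed with probability at most $\pi_d=(\Delta/d)^{1/(k-2)-\eps}$. For each such vertex which is missed, independently choose a uniformly random edge containing it, and set this edge aside. The maximum degree is now at most $d-1$.

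Fix a vertex $u$, and let $Y_d$ be the number of edges containing $u$ which are set aside at this step. Given the matching, $Y_d$ is at most a sum of independent Bernoulli variables with total mean $\mu_d\leq k$. Conditionally on the earlier steps, $\E\mu_d\leq k\pi_d$, so by convexity
\[
\E e^{Y_d}\leq \E e^{2\mu_d}\leq 1+e^{2k}\pi_d.
\]
By Markov's inequality and a union bound, with positive probability the edges set aside have maximum degree at most $e^{2k}\sum_d\pi_d+\log (2n)$. Here $\sum_d\pi_d\leq \eps^{-1}D(\Delta/D)^{1/(k-2)-\eps}$. A $k$-graph with maximum degree $d$ can be coloured greedily with $kd$ colours. Doing so for the edges set aside, and for the final hypergraph of maximum degree at most $d_0$, gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
We may assume that $D\geq(\log n)^C/k$, as otherwise we can colour greedily. Let $s=\lfloor D^{1-1/(k-1)+\eps}\rfloor\leq D$, and take lists of size $D+s$. Reserve each colour independently with probability $s/4D$. By Chernoff's bound, we can assume that every list has between $s/8$ and $s$ reserved colours. Choose $D$ unreserved colours from each list.

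Form a $(k+1)$-graph with an edge $\{e\}\cup\{(v,i):v\in e\}$ of weight $1/D$ for each $e\in E(H)$ and each colour $i$ chosen for $e$. This is a fractional matching with codegrees at most $1/D$, in which each $e\in E(H)$ has load 1. Pad it, and apply Theorem~\ref{thm:tech} with $\eps/4$ to the indicator functions of the sets $\{e:v\in e\}$, $v\in V(H)$, in the first copy. We get a proper partial colouring whose uncoloured edges have maximum degree at most $2D^{1-1/(k-1)+\eps/2}<s/8k$. These can be coloured greedily with reserved colours.
\end{proof}

\subsection{Constants and noise}\label{sec:noise}
The rest of the proof concerns Theorem~\ref{thm:tech}, so fix $H$ and $x$ as there. By merging repeated edges, we may assume that $|E|\leq |V|^k$. Take
\[
\alpha\ll c\ll\delta\ll\theta\ll 1/R\ll 1/K\ll 1/m\ll\eps\ll 1/k,
\]
with $R,m$ integers, and set
\begin{gather*}
t=(k-2)m+2,\qquad L=\alpha^{-c},\qquad q=\alpha^c,\qquad \eta=\alpha^{\eps/10},\\
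p_0=\alpha^\delta,\qquad p_*=\alpha^{\frac1{k-2}-\eps},\qquad \lambda=\alpha^{1-\eps/4},\qquad\sigma=\alpha^{1-\eps/3}.
\end{gather*}
Asymptotic notation refers to $\alpha\to0$. Constants in $O(\cdot)$ may depend on $\theta$ and the constants to its right, but not on $\delta$ or $c$. Constants in $O_k(\cdot)$ depend only on $k$. We write $X\lesssim Y$ for $X\leq\alpha^{-O(\delta)}Y$, so that $L,1/q,1/p_0\lesssim1$. An event holds \emph{with very high probability (wvhp)} if it fails with probability at most $\exp(-L^2+O(L))$. We take union bounds over $\exp(O(L))$ such events without comment.

\begin{defn}
Let $\mu\geq0$ be a vector. A random vector $\xi$ is \emph{$\mu$-noise} if, for each fixed vector $\psi$, wvhp
\[
|\ip{\psi}{\xi}|\lesssim \sqrt{\ip{\mu}{\psi^2}}+\|\psi\|_\infty.
\]
A random vector $\mu'\geq 0$ is \emph{$\mu$-bounded} if, for each fixed $\psi\geq0$, wvhp $\ip{\mu'}{\psi}\lesssim\ip{\mu}{\psi}+\|\psi\|_\infty$.
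\end{defn}

The implicit constants do not depend on $\psi$. We will use the following facts throughout.

\begin{prop}\label{prop:noise}
\begin{enumerate}[label=\textup{\roman*)}]
\item If $\xi$ is $\mu$-noise and $A$ is a non-negative matrix with column sums $O(1)$, then $A\xi$ is $A\mu$-noise.
\item If $\mu'\geq0$ is the sum of $\mu$-noise and a vector which is $\lesssim\mu$, then $\mu'$ is $\mu$-bounded.
\item If $\mu'$ is $\mu$-bounded, and $\xi$ is $\mu'$-noise conditionally on information determining $\mu'$, then $\xi$ is $\mu$-noise.
\item If $X$ has independent Bernoulli or Poisson coordinates and $\E X\lesssim \mu$, then $X-\E X$ is $\mu$-noise.
\end{enumerate}
\end{prop}
\begin{proof}
For i), the Cauchy--Schwarz inequality gives $(A^{\mathsf T}\psi)^2\leq O(1)A^{\mathsf T}\psi^2$. For ii), note that $\sqrt{\ip\mu{\psi^2}}\leq\ip\mu\psi+\|\psi\|_\infty$ when $\psi\geq0$. For iii), apply boundedness to $\psi^2$. Finally, iv) is Bernstein's inequality.
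\end{proof}

\subsection{Concentration inequalities}
We use two standard inequalities. If changing the $i$th of some independent variables changes a function $X$ of them by at most $c_i$, then $\Pr(|X-\E X|\geq z)\leq2\exp(-2z^2/\sum c_i^2)$ (McDiarmid~\cite{mcdiarmid}). If a martingale $N$ starts at 0, has jumps at most $b$, and has predictable quadratic variation at most $v$, then $\Pr(\sup|N|\geq z)\leq 2\exp(-z^2/(2v+2bz/3))$ (Freedman~\cite{freedman}; see~\cite[Appendix~B]{SW} for continuous time).

We also need the following bound for multilinear expressions, which is proved by an induction like that of Kim and Vu~\cite{KV}.

\begin{lemma}\label{lem:multi}
Let $r=O(1)$. Let $Z_1,\ldots,Z_r$ be independent non-negative random vectors with $\exp(O(L))$ coordinates, where $Z_i-\rho_i$ is $\rho_i$-noise for a fixed vector $\rho_i\geq 0$. Let each element $g$ of a finite set have a weight $a(g)\geq0$ and coordinates $v_1(g),\ldots,v_r(g)$, and put
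\[
w(g)=a(g)\prod_iZ_i(v_i(g)),\qquad \bar w(g)=a(g)\prod_i\rho_i(v_i(g)).
\]
Suppose that, for each non-empty $S\subset[r]$ and all $(u_i)_{i\in S}$,
\begin{equation}\label{eq:deriv}
\sum_{g:\,v_i(g)=u_i\ \forall i\in S}a(g)\prod_{i\notin S}\rho_i(v_i(g))\leq b.
\end{equation}
Then, for each $\psi$, wvhp $|\ip\psi{w-\bar w}|\lesssim\sqrt{b\ip{\bar w}{\psi^2}}+b\|\psi\|_\infty$.
\end{lemma}
\begin{proof}
We use induction on $r$, where the case $r=0$ is trivial. Define $w'$ like $w$, but with $\rho_r$ in place of $Z_r$. By induction, $\ip\psi{w'-\bar w}$ satisfies the required bound. Applying this to $\psi^2$ also gives $\ip{w'}{\psi^2}\lesssim\ip{\bar w}{\psi^2}+b\|\psi\|_\infty^2$. By induction again, wvhp
\[
\sum_{g:\,v_r(g)=u}a(g)\prod_{i<r}Z_i(v_i(g))\lesssim b\qquad\text{for every }u.
\]
Condition on $Z_1,\ldots,Z_{r-1}$ with these properties. Then $\ip\psi{w-w'}=\ip{\phi}{Z_r-\rho_r}$ for a fixed vector $\phi$ with $\|\phi\|_\infty\lesssim b\|\psi\|_\infty$. By the Cauchy--Schwarz inequality, $\ip{\rho_r}{\phi^2}\lesssim b\ip{w'}{\psi^2}$. The result follows, as $Z_r-\rho_r$ is $\rho_r$-noise.
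\end{proof}

\section{A semi-random matching without bias}\label{sec:greedy}
We need a version of the semi-random method in which each edge is chosen in proportion to its weight, even when the loads are uneven. We get this by continually reweighting the surviving edges. Similar reweightings are used by Ford, Green, Konyagin, Maynard and Tao~\cite{FGKMT} and by Blikstad, Svensson, Vintan and Wajc~\cite{BSVW}.

\begin{lemma}\label{lem:greedy}
Let $r=O(1)$, $1\leq T=O(\delta\log(1/\alpha))$ and $\beta e^{10rT}L^3\leq1$. Let $G$ be a hypergraph with $\exp(O(L))$ vertices and non-empty edges of size at most $r$, which may be repeated. Let $w\geq0$ be edge weights with loads at most $1+\beta$ and codegrees at most $\beta^2$. Then there is a random matching $M$ in $G$ such that $\one_M-(1-e^{-T})w$ is $w$-noise. Moreover, it can be coupled so that the following hold.
\begin{enumerate}[label=\textup{\roman*)}]
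\item $\one_M\leq X$, where $X$ has independent Poisson coordinates and $\E X=Te^{2rT}w$.
\item If all the loads are $1$, then wvhp the uncovered vertices lie in a set which contains each vertex independently with probability $e^{-T/2r}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $w_0=w$ and $M_0=\emptyset$, and run the following process for times $\tau\in[0,T]$. Each edge $g$ is added to the matching at rate $w_\tau(g)$. When this happens, all edges meeting $g$, including $g$, get weight 0. Between these jumps,
\[
\frac{d}{d\tau}w_\tau(g)=(\Lambda_\tau(g)-1)w_\tau(g),\qquad\text{where }\Lambda_\tau(g)=\sum_{g'\cap g\neq\emptyset}w_\tau(g').
\]
Stop if some load reaches 2. Until then $\Lambda_\tau\leq 2r$, so $w_\tau\leq e^{2rT}w$. This bound on the rates gives i).

We first show that wvhp the process does not stop early. Let $\ell_\tau$ be the load of a vertex $v$, and consider it up to the time at which $v$ is covered. An edge $g\ni v$ is destroyed by edges not containing $v$ at rate $\Lambda_\tau(g)-\ell_\tau$. Hence
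\[
d\ell_\tau=\ell_\tau(\ell_\tau-1)\,d\tau+dN_\tau,
\]
where the martingale $N$ has jumps at most $re^{2rT}\beta^2$ and predictable quadratic variation at most $4r^2Te^{2rT}\beta^2$. By Freedman's inequality, wvhp $|N|\leq L^2e^{2rT}\beta$ throughout. Gr\"onwall's inequality then gives $\ell_\tau-1\leq 2L^2e^{(2r+2)T}\beta<1/2$. If $\ell_0=1$, it gives the same bound on $|\ell_\tau-1|$.

Including its jumps, $w_\tau$ has drift $-w_\tau$, while $\one_{M_\tau}$ has drift $w_\tau$. Therefore
\[
Y_\tau=\one_{M_\tau}+(1-e^{\tau-T})w_\tau
\]
is a martingale, with $Y_0=(1-e^{-T})w$ and, if the process does not stop early, $Y_T=\one_M$. When $g$ is added, $\ip\psi{Y_\tau}$ changes by at most $|\psi(g)|+\sum_{g'\cap g\neq\emptyset}w_\tau(g')|\psi(g')|=O(\|\psi\|_\infty)$. By the Cauchy--Schwarz inequality, its predictable quadratic variation grows at rate at most $(2+8r^2)\ip{w_\tau}{\psi^2}\lesssim\ip w{\psi^2}$. Freedman's inequality now shows that $\one_M-(1-e^{-T})w$ is $w$-noise.

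For ii), whenever an edge is added, mark one of its vertices uniformly at random. An uncovered vertex with load at least $1/2$ is marked at rate at least $1/2r$, and we thin these marks to rate exactly $1/2r$. Once the vertex is covered, or its load drops below $1/2$, or the process stops, we mark it instead by an independent clock of rate $1/2r$. The marks now have constant rates and are never simultaneous, so they form independent Poisson processes. Wvhp, every uncovered vertex is unmarked at time $T$.
\end{proof}

\section{Correcting imbalances}\label{sec:imbalance}
For distinct $u,v\in V$, let $P(u,v)=\frac{1}{k-1}\sum_{e\ni u,v}x(e)$, and let $P(v,v)=0$. This is a symmetric stochastic matrix with entries at most $\alpha$, so its rows have Euclidean norm at most $\sqrt\alpha$. For $h\in\R^V$, define $h^*\in\R^E$ by $h^*(e)=x(e)\sum_{v\in e}h(v)$. Then
\begin{equation}\label{eq:star}
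\partial h^*=h+(k-1)Ph.
\end{equation}
We measure imbalance with the following sets.

\begin{defn}
For $a,s\geq0$, let $\cK(a,s)$ be the set of $h\in\R^V$ for which there are $y\in\R^E$ and $z\in\R^V$ with
\[
P^2h=P^2\partial y+z,\qquad |y|\leq ax,\qquad \|z\|_\infty\leq s.
\]
\end{defn}

These sets are symmetric, and $\cK(a,s)+\cK(a',s')\subset\cK(a+a',s+s')$. Also, $h\in\cK(0,s)$ if $\|h\|_\infty\leq s$ or $\|Ph\|_\infty\leq s$. Our key lemma says that noise on the edges causes very little imbalance.

\begin{lemma}\label{lem:ridge}
Let $a>0$ be fixed. If $\xi\in\R^E$ is $ax$-noise, then wvhp $\partial\xi\in\cK(\eta a,\eta\lambda)$.
\end{lemma}
\begin{proof}
For each $e\in E$, let $b_e=P\one_e\in\R^V$, where $e$ is viewed as a set of vertices. Let
\[
Q=\lambda I+\sum_eax(e)b_eb_e^{\mathsf T},\qquad u=Q^{-1}P\partial\xi,\qquad y(e)=ax(e)\ip{b_e}u.
\]
Then $P\partial y=(Q-\lambda I)u=P\partial\xi-\lambda u$, so $P^2\partial\xi=P^2\partial y+\lambda Pu$. It is therefore enough to show that wvhp $|\ip bu|\leq\eta$ whenever $b$ is one of the vectors $b_e$ or a row of $P$.

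All of these vectors have norm at most $k\sqrt\alpha$. We have $\ip bu=\ip\psi\xi$ for the fixed vector $\psi(e)=b^{\mathsf T}Q^{-1}b_e$, which satisfies $\|\psi\|_\infty\leq k^2\alpha/\lambda$ and
\[
\ip{ax}{\psi^2}=b^{\mathsf T}Q^{-1}(Q-\lambda I)Q^{-1}b\leq b^{\mathsf T}Q^{-1}b\leq k^2\alpha/\lambda.
\]
As $\alpha/\lambda=\alpha^{\eps/4}$, wvhp $|\ip bu|\lesssim\alpha^{\eps/8}$, and hence $|\ip bu|\leq\eta$.
\end{proof}

We also need to control arbitrary weights on a random set of edges. The next lemma does this by symmetrisation and contraction, as in Talagrand's work on subspaces of $L_1$~\cite{talagrand}. We use the contraction principle~\cite[Theorem~4.12]{LT} in the following form: for independent random signs $\epsilon_i$ and a bounded set of vectors $\phi$,
\[
\E\sup_\phi\Big|\sum_i\epsilon_i|\phi_i|\Big|\leq2\E\sup_\phi\Big|\sum_i\epsilon_i\phi_i\Big|.
\]

\begin{lemma}\label{lem:contract}
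Let $0<a\lesssim1$. Let $\xi=\sum_iB_iy_i$, where the $B_i$ are independent Bernoulli or Poisson variables, and the $y_i\in\R^E$ are non-negative with $\|y_i\|_1\leq k$. Suppose that $\E\xi\leq ax$. Then, with probability $1-O(\eta)$, every $y$ with $|y|\leq\xi$ has $\partial y\in\cK(2a,2\lambda)$.
\end{lemma}
\begin{proof}
Let $N(y)=\min\{r\geq0:\partial y\in\cK(ra,r\lambda)\}$. This is a seminorm on $\R^E$ with $N(y)\leq\|y\|_1/\lambda$. Thus $N(y)=\sup_{\phi\in\Phi}\ip\phi y$ for some bounded symmetric set $\Phi\ni 0$. As $N(y)\leq1$ whenever $|y|\leq ax$, we have $\ip{|\phi|}{ax}\leq1$ for each $\phi\in\Phi$. Therefore
\[
\sup_{|y|\leq\xi}N(y)\leq1+F(\xi),\qquad\text{where }F(\zeta)=\sup_{\phi\in\Phi}\ip{|\phi|}{\zeta-\E\xi}\geq0.
\]
By Markov's inequality, it suffices to show that $\E F(\xi)=O(\eta)$.

As $F$ is convex, $\E F(\xi)$ does not decrease if each Bernoulli variable is replaced by a Poisson variable with the same mean. Nor does it decrease if each copy of $y_i$ is then replaced, independently, by $k\one_{\{e\}}$ with probability $y_i(e)/k$ for each $e$, and by 0 otherwise. The resulting vector is $kX$, where $X$ has independent Poisson coordinates and $\E X=\E\xi/k$.

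Let $X'$ be an independent copy of $X$. Given $X+X'$, the vector $X-X'$ is obtained by giving the points of $X+X'$ independent random signs. Jensen's inequality and the contraction principle give
\[
\E F(\xi)\leq k\E\sup_{\phi\in\Phi}\ip{|\phi|}{X-X'}\leq2k\E N(X-X').
\]
Now $X-X'$ is $ax$-noise, so wvhp $N(X-X')\leq\eta$ by Lemma~\ref{lem:ridge}. As $\E N(X-X')^2\leq\exp(O(L))$, it follows that $\E N(X-X')\leq2\eta$.
\end{proof}

\section{The initial matching}\label{sec:initial}

\subsection{Set up and labels}\label{sec:labels}
Apply Lemma~\ref{lem:greedy} to $x$ with $r=k$, $\beta=\sqrt\alpha$ and $T=2k\delta\log(1/\alpha)$. This gives a matching $M_0$ with uncovered set $U_0$, and a Poisson vector $X\geq\one_{M_0}$ with $\E X\lesssim x$. In particular, $\one_{M_0}$ is $x$-bounded. Wvhp, $U_0$ lies in a random set which contains each vertex independently with probability $p_0$. Furthermore, $\one_{U_0}=\partial(x-\one_{M_0})$, and $x-\one_{M_0}$ is the sum of $p_0^{2k}x$ and $x$-noise. As $1/p_0\lesssim1$, this noise is also $p_0x$-noise, so by Lemma~\ref{lem:ridge}, wvhp
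\begin{equation}\label{eq:start}
\one_{U_0}\in\cK(p_0,\sigma).
\end{equation}

Let $p_j=p_0K^{-j}$, and let $J$ be maximal with $p_J\geq p_*$. We will use rounds $j=0,\ldots,J-1$, where $J\leq\log(1/\alpha)/\log K$. The \emph{stages} of a round are the nodes of a complete $t$-ary tree of height $R$. Give each of its $B=t^R$ leaves one label, and each other stage $m-1$ labels, with all the labels distinct.

In round $j$, each edge of $M_0$ which is still unlabelled independently receives at most one label, taking each with probability $q$. Each vertex also independently receives a uniformly random leaf as its \emph{index} for that round. Let $\cF$ be the $\sigma$-field generated by the process giving $M_0$, together with the labels and indices of all the rounds.

Let $N_j$ be the set of edges of $M_0$ which are unlabelled at the start of round $j$. Let $C_j$ be the set of their vertices, and let $D_j=V\setminus C_j$. For a label $\ell$, let $\chi_{j,\ell}$ be $1/q$ times the indicator of the vertices in edges which receive $\ell$ in round $j$. We also use $\chi_{j,\ell}(f)$ for its value on an edge $f\in N_j$. The \emph{profiles available in round $j$} are $\one_{U_0}/p_0$ and the functions $\chi_{i,\ell}$ with $i<j$. Note that $\one_{D_j}$ is a non-negative combination of these, with coefficients summing to at most some $\gamma=O(qJ)=o(1)$. We take $\gamma\geq p_0$.

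Call an edge of $H$ \emph{good} if it meets each edge of $M_0$ in at most one vertex, and let $E_j$ be the set of good edges inside $C_j$.

\begin{lemma}\label{lem:initial}
With probability $1-o(1)$, the following hold.
\begin{enumerate}[label=\textup{\textbf{A\arabic*}}]
\item If $|y|\leq\one_{M_0}$, then $\partial y\in\cK(\alpha^{-O(\delta)},\sigma)$.\label{A1}
\item Each profile $\chi$ satisfies $P\chi\leq2$, and $\partial y\in\cK(2k,\sigma)$ whenever $|y|\leq\chi^*$.\label{A2}
\item At each vertex, the edges which are not good have total $x$-weight at most $\sigma$.\label{A3}
\item For each $j$, we have $\one_{D_j}\in\cK(4\gamma,3\sigma)$, and hence $\one_{C_j}\in\cK(2,3\sigma)$.\label{A4}
\end{enumerate}
\end{lemma}
\begin{proof}
For \ref{A1}, apply Lemma~\ref{lem:contract} to $X$.

The first part of \ref{A2} follows from Bernstein's inequality, as $P$ has entries at most $\alpha$. For the second part, condition on $M_0$. The vector $q\chi_{j,\ell}^*$ is a sum of the vectors $(\one_f)^*$, $f\in M_0$, each of total weight $k$ and included independently with probability at most $q$. Its mean is at most $kqx$, so Lemma~\ref{lem:contract} applies. Dividing by $q$ gives the claim, as $2\lambda/q\leq\sigma$. For $\one_{U_0}/p_0$, argue in the same way with the random set containing $U_0$. The total failure probability is $O(\eta J)$.

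For \ref{A3}, fix $v$. For $f\in E$, let $\psi(f)$ be the $x$-weight of the edges $e\ni v$ with $|e\cap f|\geq2$. Then $\|\psi\|_\infty\leq k\alpha$ and $\ip x\psi\leq k^2\alpha$, so wvhp $\ip{\one_{M_0}}\psi\lesssim\alpha$.

For \ref{A4}, note that $\one_{M_0\setminus N_j}=\gamma'\one_{M_0}+\xi$, where $0\leq\gamma'\leq\gamma$ and $\xi$ is $x$-noise. Thus $\one_{D_j}=(1-\gamma')\one_{U_0}+\gamma'\partial x+\partial\xi$, and we can use \eqref{eq:start} and Lemma~\ref{lem:ridge}.
\end{proof}

The labels and indices of a round are revealed only when they are needed. If one of our asserted properties is found to fail, we abandon the construction and regard all later assertions as true. The total probability of abandoning it will be $o(1)$.

\subsection{Prescribing loads}
We now show that a bounded vector with small imbalance is almost exactly the vector of loads of some small weights on $E_j$.

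\begin{lemma}\label{lem:solve}
Let $h\in\cK(a,s)$ be supported on $C_j$, with $\|h\|_\infty\leq a$ and $s\geq a\sigma$. Then there is some $y$ supported on $E_j$ with $|y|\leq O_k(a)x$ and $\|\partial y-h\|_\infty=O_k(s)$.
\end{lemma}
\begin{proof}
Take $y_0$ with $|y_0|\leq ax$ such that $g=h-\partial y_0$ has $\|P^2g\|_\infty\leq s$. Note that $\|g\|_\infty\leq2a$. Let $y_1=y_0+g^*-(k-1)(Pg)^*$. Then $|y_1|\leq O_k(a)x$ and, by \eqref{eq:star}, $\partial y_1=h-(k-1)^2P^2g$.

Let $y'$ and $y''$ be the restrictions of $y_1$ to $E_j$ and to the edges meeting $D_j$, respectively. By \ref{A3},
\[
h=\partial y'+\partial y''+z,\qquad\text{where }\|z\|_\infty=O_k(s).
\]
Let $h'=\one_{C_j}\partial y''$. As $h$ and $\partial y'$ vanish on $D_j$, we have
\[
h=\partial y'+h'+\one_{C_j}z\qquad\text{and}\qquad h'=\partial y''+\one_{D_j}z.
\]
By \ref{A2}, $P\one_{D_j}\leq2\gamma$. This gives $\|h'\|_\infty=O_k(\gamma a)$ and $\one_{D_j}z\in\cK(0,O_k(\gamma s))$. As $|y''|\leq O_k(a)(\one_{D_j})^*$, \ref{A2} also gives $\partial y''\in\cK(O_k(\gamma a),O_k(\gamma s))$. Since $\gamma=o(1)$, the vector $h'$ satisfies the hypotheses of the lemma with $a/2$ and $s/2$. Iterating, and summing the vectors $y'$, proves the lemma.
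\end{proof}

Let $x'$ be the restriction of $x$ to $E_j$, and let $h=\one_{C_j}-\partial x'=\partial(x-x')-\one_{D_j}$. By \ref{A2}--\ref{A4}, Lemma~\ref{lem:solve} applies to $h$ with $a=O_k(\gamma)$ and $s=O_k(\sigma)$. Adding the resulting vector to $x'$, we get weights $x_j$ supported on $E_j$ with
\begin{equation}\label{eq:xj}
x/2\leq x_j\leq2x\ \text{ on }E_j,\qquad\|\partial x_j-\one_{C_j}\|_\infty=O_k(\sigma).
\end{equation}
These are determined before the labels of round $j$ are revealed.

\subsection{Counting alternating paths}
\begin{defn}
A \emph{path} is a sequence $g=(e_1,f_1,e_2,\ldots,f_{m-1},e_m)$ of edges of $H$, with an ordering of each $e_i$, such that the last vertex of $e_i$ and the first vertex of $e_{i+1}$ are distinct vertices of $f_i$, for each $i<m$. These $2(m-1)$ positions are the \emph{links}. The vertices in the other $t$ positions of the edges $e_i$ are the \emph{inputs} $v_1(g),\ldots,v_t(g)$. The other $k-2$ vertices of each $f_i$ are the \emph{outputs}.
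\end{defn}

We do not require any further distinctness here, as this will come from the labels. The next lemma is where the exponent $1/(k-2)$ arises.

\begin{lemma}\label{lem:paths}
Wvhp the following holds for each round, all distinct labels $\ell_1,\ldots,\ell_{m-1}$, each $S\subset[t]$ with $|S|\geq2$, and all vertices $(u_i)_{i\in S}$. Let $W$ be the sum of $\prod_ix(e_i)$ over the paths with $v_i(g)=u_i$ for $i\in S$ in which each $f_i$ is an edge of $M_0$ receiving $\ell_i$ in that round. Then $W\lesssim\alpha^\eps p_*^{|S|-1}$.
\end{lemma}
\begin{proof}
Label the points of $X$ outside $M_0$ by the same rule as $M_0$. The points receiving $\ell_1,\ldots,\ell_{m-1}$ in the given round form independent Poisson vectors with means $\lesssim x$. We bound $W$ by letting each $f_i$ range over these points, and apply Lemma~\ref{lem:multi} with $\psi=1$. It is enough to prove the following. For any $F\subset[m-1]$, possibly empty, if the edges $f_i$ with $i\in F$ are also prescribed, then the sum of $\prod_ix(e_i)\prod_{i\notin F}x(f_i)$ over all such paths in $H$ is $O(\alpha^\eps p_*^{|S|-1})$.

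At the cost of a constant factor, we may prescribe the two links of each $f_i$ with $i\in F$. Cut the path into segments at the edges $f_i$ with $i\notin F$. Call a segment \emph{active} if it has a prescribed position. An inactive segment is a single edge, while in an active segment every $e_i$ has a prescribed position. For an active segment $I$, let $n_I$ be the number of its edges $e_i$ with at least two prescribed positions. The sum over the edges in $I$ is $O(\alpha^{n_I})$.

Given the edges in the active segments, the part of the path between two consecutive active segments sums to a constant times an entry of a positive power of $P$, which is $O(\alpha)$. The parts before the first active segment and after the last sum to $O(1)$. The whole sum is therefore $O(\alpha^d)$, where
\[
d=\sum_{I}(n_I+1)-1.
\]

Suppose that $e_i$ has $k_i$ prescribed positions. The number of prescribed inputs in $I$ is $2+\sum_{e_i\in I}(k_i-2)$. This is at most $1+(k-2)n_I$, unless $k_i=k$ for every $e_i\in I$. If this exception does not occur, then $|S|-1\leq(k-2)d$. As $\alpha^{1/(k-2)}=\alpha^\eps p_*$, we get $\alpha^d\leq\alpha^\eps p_*^{|S|-1}$. If it does occur, then $I$ is the whole path, $|S|=t$ and $d=m$. In this case $\alpha^d=(\alpha^\eps p_*)^{t-2}\leq\alpha^\eps p_*^{t-1}$, as $t\geq3+1/\eps$.
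\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:rounds}
Let $s_j=C_1^j\sigma$, where $C_1$ is a large constant depending only on $k$. As $K$ is large, $s_J\leq\alpha^{1-\eps/2}\leq\alpha^{\eps/2}p_*$. We will construct matchings $M_j$, $0\leq j\leq J$, whose uncovered sets $U_j$ satisfy the following.
\begin{enumerate}[label=\textbf{B\arabic*}]
\item $N_j\subset M_j$, and so $U_j\subset D_j$.\label{B1}
\item $\one_{U_j}=\rho+\nu$, where $0\leq\rho\leq p_j\bar\chi$ for a convex combination $\bar\chi$ of the profiles available in round $j$, and $\nu$ is $p_j\one$-noise. The bound for $\ip\psi\nu$ holds wvhp for every $\cF$-measurable $\psi$, with an implicit factor independent of $j$.\label{B2}
\item $\one_{U_j}\in\cK(p_j,s_j)$.\label{B3}
\end{enumerate}
This will prove the theorem. Indeed, profiles are $\lesssim1$ and $p_J\leq Kp_*$, so \ref{B2} gives that wvhp $\omega(U_J)\lesssim p_*\omega(V)+1$ for all $\omega\in\Omega$.

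For $j=0$ these properties hold with $\nu=0$, by \eqref{eq:start}. Suppose that they hold for some $j<J$, and write $U=U_j$, $p=p_j$, $s=s_j$ and $\chi_\ell=\chi_{j,\ell}$. In this section, Lemma~\ref{lem:greedy} is always applied with $e^{-T}=\theta$ and $\beta=\alpha^{\delta/3}$, using fresh randomness. If its hypotheses fail at some stage, that stage does nothing. Note that $p/q=o(\beta^2)$. No round uses the labels or indices of a later round, so estimates which hold conditionally on the earlier rounds and the current labels and indices still hold if we also condition on $\cF$.

\subsection{Choosing the weights}
For $u\in D_j$, restrict $x$ to the good edges consisting of $u$ and $k-1$ vertices of $C_j$. By \ref{A2} and \ref{A3}, these have total weight at least $1/2$. Let $A_u\in\R^E$ be this restriction, scaled to have total weight 1. Let $A$ be the matrix with these columns, and with zero columns for $u\in C_j$. It is $\cF$-measurable, and $A\one\leq2x$.

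Consider $A\one_U=A\rho+A\nu$. We have $A\rho\leq2p\bar\chi^*$, so $\partial A\rho\in\cK(4kp,\sigma)$ by \ref{A2}. The vector $A\nu$ is $px$-noise, so Lemma~\ref{lem:ridge} applies to it, and $A\one_U$ is $px$-bounded. Together with \ref{B3}, this shows that wvhp
\[
h:=\partial A\one_U-\one_U\in\cK(O_k(p),O_k(s)).
\]
The vector $h$ is supported on $C_j$, and $0\leq h\leq2(k-1)P\one_U$. Here $P\rho\leq2p$, and wvhp $|P\nu|\lesssim\sqrt{\alpha p}+\alpha$, so $\|h\|_\infty=O_k(p)$.

Take $y$ from Lemma~\ref{lem:solve} for $h$. By \eqref{eq:xj}, there is a constant $C_2$, depending only on $k$, such that $\tilde p=C_2p$ satisfies $\tilde px_j\geq|y|$. Let $w=A\one_U+\tilde px_j-y$. Then $0\leq w\leq2x$, the vector $w$ is $px$-bounded, and
\begin{equation}\label{eq:w}
\partial w=\one_U+\tilde p\one_{C_j}+z,\qquad\text{where $z$ is supported on $C_j$ and }\|z\|_\infty=O_k(s).
\end{equation}
Thus the loads on $C_j$ are uniform up to a relative error $O(\alpha^{\eps/2})$.

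\subsection{Revealing the labels}\label{sec:reveal}
We now reveal the labels and indices of round $j$. We first record two consequences of McDiarmid's inequality. Let $w'$ be $w$ or $x_j$. For each edge $e$, let $0\leq\Pi(e)\lesssim1$ depend only on the labels of the edges of $N_j$ meeting $e$, and on the index of its vertex in $D_j$, if it has one.
\begin{enumerate}[label=\textbf{C\arabic*}]
\item $w'\Pi-\E(w'\Pi)$ is $w'$-noise.\label{C1}
\item Condition on the label of the edge of $N_j$ containing $v$, or on the index of $v$ if $v\in D_j$. Then wvhp $\partial(w'\Pi)(v)$ differs from its conditional mean by $\lesssim\sqrt{\alpha\,\partial w'(v)}$.\label{C2}
\end{enumerate}
For \ref{C1}, one label or index changes $\ip\psi{w'\Pi}$ by $c_i\lesssim\sum w'(e)|\psi(e)|$, summed over edges of total weight $O(1)$. By the Cauchy--Schwarz inequality, $\sum c_i^2\lesssim\ip{w'}{\psi^2}$. For \ref{C2}, each other label or index has effect $c_i\lesssim\alpha$, and $\sum c_i\lesssim\partial w'(v)$.

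For each leaf $b$, let $\hat\chi_b$ equal $\chi_\ell$ on $C_j$, where $\ell$ is the label of $b$. On $D_j$, let it be $B$ times the indicator of having index $b$. Put
\[
w_b(e)=\frac{w(e)}B\prod_{v\in e}\hat\chi_b(v).
\]
As $w$ is supported on good edges, the factors are independent and $\E w_b=w/B$. For any stage $b$, let $\bar\chi_b$ be the average of $\chi_\ell$ over its labels. By \ref{C2}, \eqref{eq:xj} and \eqref{eq:w}, wvhp we have the following.
\begin{enumerate}[label=\textbf{C\arabic*},start=3]
\item Each $u\in U$ with index $b$ has $\partial w_b(u)=1\pm\eta$. Each $v\in C_j$ has $\partial w_b(v)=(1\pm\eta)(\tilde p/B)\bar\chi_b(v)$.\label{C3}
\item For each $v\in C_j$ and all labels $\ell_2,\ldots,\ell_k$, summing over ordered edges starting at $v$,\label{C4}
\[
\sum_{e=(v,u_2,\ldots,u_k)}\frac{x_j(e)}{(k-1)!}\prod_{i=2}^k\chi_{\ell_i}(u_i)=1\pm\eta.
\]
\end{enumerate}
The value of $\partial w_b(u)$ in \ref{C3} is determined by $A_u$ and the labels, and so by $\cF$. By linearity, \ref{C4} also holds with functions $\bar\chi_b$ in place of any of the $\chi_{\ell_i}$.

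\subsection{Running the stages}
In this subsection we condition on the earlier rounds and on the current labels and indices. Let
\[
r_0=(k-1)(1-\theta)\tilde p/B,\qquad r_{i+1}=(t-k)(1-\theta)r_i.
\]
All of $r_0,\ldots,r_R$ are constant multiples of $p$. A stage $b$ at height $i$ will remove only edges with its own labels. It will produce a set $Z_b$ of uncovered vertices from these edges, such that
\begin{equation}\label{eq:stage}
\one_{Z_b}-\rho_b\text{ is $\rho_b$-noise, for a fixed vector }\rho_b=(1\pm O(\eta))r_i\bar\chi_b.
\end{equation}
The set $Z_b$ will depend only on the randomness used at $b$ and its descendants. Hence the sets produced by the children of a stage are independent.

\smallskip\noindent\textbf{Leaves.}
Represent each edge $e$ with $w_b(e)>0$ by the $k$-set consisting of its vertex in $U$, if any, and the edges of $N_j$ which it meets. By \ref{C3}, vertices of $U$ have load at most $1+\eta$, and edges of $N_j$ have load $O(p/q)$. Every pair in one of these $k$-sets includes an edge of $N_j$, so the codegrees are $O(p/q)$. Lemma~\ref{lem:greedy} gives a set $G_b$ of edges with disjoint representatives such that
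\begin{equation}\label{eq:leaf}
\one_{G_b}-(1-\theta)w_b\text{ is $w_b$-noise.}
\end{equation}
Add these edges to the matching, and remove the edges of $N_j$ which they meet. Each removed edge has $k-1$ vertices which are now uncovered, and these vertices form $Z_b$. By \eqref{eq:leaf}, \ref{C3} and Proposition~\ref{prop:noise}\,i), we have \eqref{eq:stage}.

\smallskip\noindent\textbf{Other stages.}
Let $b$ have labels $\ell_1,\ldots,\ell_{m-1}$ and children $b_1,\ldots,b_t$, and let $r$ be the value of $r_i$ for the children. For each path $g$ with all $e_i\in E_j$ and all $f_i\in N_j$, let
\[
w_b(g)=r\prod_{i=1}^m\frac{x_j(e_i)}{(k-1)!}\ \prod_{i=1}^{m-1}\frac{\chi_{\ell_i}(f_i)}{k-1}\ \prod_{i=1}^t\frac{\one_{Z_{b_i}}(v_i(g))}r.
\]
Define $\bar w_b$ in the same way, with $\rho_{b_i}$ in place of $\one_{Z_{b_i}}$. We sum from the two ends of the path inwards, using \ref{C4} at each $e_i$, and the $k-1$ choices for the second link at each $f_i$. This gives the following totals of $\bar w_b$, each up to a factor $1\pm O(\eta)$.
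\begin{enumerate}[label=\textbf{D\arabic*}]
\item The paths with $v_i(g)=v$ have weight $\rho_{b_i}(v)$.\label{D1}
\item The paths with $f_i=f$ have weight $kr\chi_{\ell_i}(f)$. The paths in which $v$ is an output of $f_i$ have weight $(k-2)r\chi_{\ell_i}(v)$.\label{D2}
\item The paths in which $e_i$ is an ordering of $e$ have weight $krx_j(e)\Pi(e)$. Here $\Pi(e)$ is an average of products of $k$ functions $\chi_\ell$, evaluated at the distinct vertices of $e$, so it has mean 1 over the choice of labels.\label{D3}
\end{enumerate}

Represent each path with $w_b(g)>0$ by the set consisting of its inputs and its edges $f_i$. The labels ensure that these objects are disjoint, and that each object can occur in only one position. We check the hypotheses of Lemma~\ref{lem:greedy} using Lemma~\ref{lem:multi}. If the inputs indexed by $S$ are prescribed, then the left-hand side of \eqref{eq:deriv} is $\lesssim p^{1-|S|}W$, with $W$ as in Lemma~\ref{lem:paths}. For $|S|=1$ this is $\lesssim1$, as then $W=O(1)$. For $|S|\geq2$ it is $\lesssim\alpha^\eps$, by Lemma~\ref{lem:paths} and as $p\geq p_*$. Therefore wvhp the following hold.
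\begin{itemize}
\item Each $v\in Z_{b_i}$ has load $1\pm O(\eta)$. Indeed, Lemma~\ref{lem:multi} applied to the other $t-1$ sets shows that the load differs by $\lesssim\alpha^{\eps/2}$ from the value $1\pm O(\eta)$ given by \ref{D1}.
\item Any two inputs have codegree $\lesssim\alpha^\eps$, by Lemma~\ref{lem:multi} applied to the other $t-2$ sets.
\item Each $f\in N_j$ has load at most $O(p/q)+\eta\leq\beta^2$, which also bounds all codegrees involving $f$. To see this, apply Lemma~\ref{lem:multi} to the paths with $f_i=f$, and use \ref{D2}. For these paths the left-hand side of \eqref{eq:deriv} is $\lesssim\alpha$ when $|S|=1$. This is because, summing outwards from $f$, we reach the edge containing the prescribed input with two of its vertices already fixed.
\end{itemize}
Lemma~\ref{lem:multi} also shows that $w_b-\bar w_b$ is $\bar w_b$-noise. Thus Lemma~\ref{lem:greedy} and Proposition~\ref{prop:noise} give a set $G_b$ of vertex-disjoint paths such that
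\begin{equation}\label{eq:inner}
\one_{G_b}-(1-\theta)\bar w_b\text{ is $\bar w_b$-noise.}
\end{equation}
For each of these paths, replace its edges $f_i$ in the matching by its edges $e_i$. Let $Z_b$ be the set of their outputs. As $(k-2)(m-1)=t-k$, \eqref{eq:inner} and \ref{D2} give \eqref{eq:stage}.

Let $M_{j+1}$ be the matching after all the stages. Only labelled edges were removed, so \ref{B1} holds.

\subsection{The new uncovered set}
Let $d_i=t^{R-i}r_i$, so that $d_0\leq kC_2p$ and $d_{i+1}=(1-\theta)(1-k/t)d_i$. As $\theta\ll1/R\ll1/K\ll1/m$,
\begin{equation}\label{eq:gain}
d:=d_R+\theta\sum_{i<R}d_i\leq\frac p{10K}.
\end{equation}

\noindent\textbf{Proof of \ref{B2}.}
The set $U_{j+1}$ has three parts: the vertices of $U$ which the leaves did not cover, the vertices of each $Z_b$ which the parent of $b$ did not use, and the set produced by the root.

By \eqref{eq:leaf} and \ref{C3}, the indicator of the first part is $\Theta\one_U$ plus $\one_U$-noise, where $\Theta$ is $\cF$-measurable and $0\leq\Theta\leq2\theta$. By \ref{B2} for $j$, this noise is $p\one$-noise. Next, let $b$ have height $i<R$. By \eqref{eq:stage}, \eqref{eq:inner} and \ref{D1}, the indicator of the unused part of $Z_b$ is $p\one$-noise plus a vector between $0$ and $3\theta r_i\bar\chi_b$. For the root $b$, the same holds for the whole of $Z_b$, with the upper bound $2r_R\bar\chi_b$.

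Add these last vectors to $\Theta\rho$ to form the new $\rho$. It is at most a combination of profiles whose coefficients sum to at most $2\theta p+3d\leq p/K$. The new $\nu$ is $\Theta\nu$ plus the $O(1)$ noise terms above.

It remains to check that the implicit factor for $\nu$, say $\Gamma$, need not increase. Relative to $p_{j+1}\one$, the vector $\Theta\nu$ has factor at most $2\theta\sqrt K\,\Gamma\leq\Gamma/2$. The new noise terms have factor $\lesssim\sqrt\Gamma$, with an implicit constant independent of $j$ and $\Gamma$, since $\Gamma$ enters only through the bound on $\sqrt{\ip{\one_U}{\psi^2}}$. Hence one sufficiently large $\Gamma=\alpha^{-O(\delta)}$ works in every round.

\smallskip\noindent\textbf{Proof of \ref{B3}.}
For edge vectors, write $\xi\approx\xi'$ if $\partial(\xi-\xi')\in\cK(o(p),o(\sigma))$. This holds in each of the following cases:
\begin{itemize}
\item $|\xi-\xi'|\lesssim\eta px$;
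\item $|\xi-\xi'|\lesssim\eta p\one_{M_0}$, by \ref{A1};
\item wvhp, if $\xi-\xi'$ is $px$-noise, by Lemma~\ref{lem:ridge}.
\end{itemize}

We apply these to the vectors of edges added and removed at each stage. The vectors $w$, $w_b$ (for leaves $b$) and $p\one_{M_0}$ are $px$-bounded, and the totals in \ref{D3} are $\lesssim px$. So the errors in \eqref{eq:leaf} and \eqref{eq:inner} contribute $px$-noise. The factors $1\pm O(\eta)$ in \ref{C3}, \ref{D2} and \ref{D3} are covered by the first two cases. Finally, replacing each function of the labels by its mean contributes $px$-noise, by \ref{C1} and Proposition~\ref{prop:noise}. We obtain the following wvhp.
\begin{itemize}
\item The leaves together add $\approx(1-\theta)w$ and remove $\approx k(1-\theta)\tilde p\one_{N_j}$.
\item A stage at height $i+1$ adds $\approx mk(1-\theta)r_ix_j$ and removes $\approx(m-1)k(1-\theta)r_i\one_{N_j}$.
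\end{itemize}
Now $\one_{U_{j+1}}=\one_U-\partial(\one_{M_{j+1}}-\one_{M_j})$ and $\partial\one_{N_j}=\one_{C_j}$. Using \eqref{eq:xj} and \eqref{eq:w}, we get
\[
\one_{U_{j+1}}\in\theta\one_U+\Big(d_0-\sum_{i<R}\frac kt(1-\theta)d_i\Big)\one_{C_j}+\cK(o(p),O_k(s)).
\]
As $\frac kt(1-\theta)d_i=d_i-d_{i+1}-\theta d_i$, the coefficient of $\one_{C_j}$ is exactly $d$. By \ref{B3} for $j$, \ref{A4} and \eqref{eq:gain},
\[
\one_{U_{j+1}}\in\cK(\theta p+2d+o(p),O_k(s))\subset\cK(p/K,C_1s).
\]
This proves \ref{B3} for $j+1$, and completes the proof of Theorem~\ref{thm:tech}.\qed

\section{Final remarks}\label{sec:final}

\noindent\textbf{Exact results.}
Our corrections are made over the reals, so they do not detect divisibility obstructions, such as the one in the addition table of $\mathbb Z_{2n}$. We therefore do not prove Conjecture~\ref{conj:MNR} itself, nor Ryser's conjecture that every Latin square of odd order has a full transversal, which is the main problem left open in~\cite{montgomery}.

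\smallskip\noindent\textbf{Dependence on the number of vertices.}
The term $(\log n)^C$ comes from union bounds. We expect that it is unnecessary, but the correction in Lemma~\ref{lem:ridge} is not local, so the local lemma does not apply directly.

\smallskip\noindent\textbf{Higher uniformities.}
An augmenting tree which adds $m$ edges and enlarges the matching needs at least $(k-2)m+2$ uncovered vertices. Heuristically, then, such trees become rare once the uncovered density falls below $D^{-1/(k-2)}$. It would be very interesting to know whether Theorem~\ref{thm:vizing} nevertheless holds for every uniformity, and whether it holds for list colouring.

\end{document}
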